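\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\mean}{mean}

\begin{document}

\title[Linearization on nine-point blow-ups]{A necessary and sufficient condition for linearizing the cubic on a nine-point blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the blow-up of the plane at nine points of a smooth cubic, and suppose that the strict transform $D$ of the cubic has non-torsion normal bundle. We determine, for every configuration of the points, whether $D$ has a holomorphic tubular neighbourhood. The criterion compares the small divisors of the normal bundle with the variation of moduli in nearby Halphen pencils. For almost every cubic, and every normal bundle with super-exponentially small divisors, we deduce that the linearizable configurations form an uncountable set of Hausdorff dimension zero. This gives explicit non-linearizable examples in a problem of Ogus. It also shows that linearizability is not determined by the normal bundle, even when $S\setminus D$ contains no compact curve.
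\end{abstract}

\maketitle

\section{Introduction}

V.\,I.\,Arnol'd~\cite{Ar} introduced small divisors into the study of an elliptic curve $D$ of self-intersection zero on a complex surface. The curve is called \emph{linearizable} if it has a neighbourhood biholomorphic to a neighbourhood of the zero section in its normal bundle $N$, with $D$ corresponding to the zero section. When $N$ is not torsion there is no formal obstruction, and Arnol'd proved convergence when $N$ is Diophantine; see \cite{GS} for more general theorems of this kind. The basic compact example is the plane blown up at nine points of a cubic. Its linear neighbourhoods are, for instance, the pieces glued by Koike--Uehara~\cite{KU} to construct K3 surfaces. Ogus~\cite[Problem 4.16]{Og} asked whether linearization can fail in this example for non-torsion $N$.

There have been two recent advances. Filip--Tosatti~\cite{FT} answered Ogus's question by showing that a dense $G_\delta$ set of configurations is not linearizable. Chen--Filip--Sun--Tosatti--Zhang~\cite{CFSTZ} proved that the weaker, transverse linearization of Ueda~\cite{Ue} always exists. These results do not decide whether a given configuration with non-Diophantine normal bundle is linearizable. In this paper we give a necessary and sufficient condition which applies to every configuration.

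\subsection{Halphen pencils and the criterion}

Fix $\Lambda=\Z+\tau\Z$ with $\tau$ in the upper half-plane $\HH$, and embed $D=\C/\Lambda$ in $\PP^2$ as a Weierstrass cubic. For $p\in\C^9$ let $S_p$ be obtained by blowing up $p_1,\dots,p_9$ in turn, each on the strict transform of the cubic. The points need not be distinct. The last strict transform, still denoted by $D$, is anticanonical, and its normal bundle is determined by
\[
\nu=p_1+\dots+p_9 \pmod\Lambda .
\]
We call $p$ linearizable if $D\subset S_p$ is. For $x\in\C^k$ we write $\|x\|$ for the distance from $x$ to $\Lambda^k$. The small divisors are the numbers $\|n\nu\|$.

If $\nu$ has finite order $n$ in $D$, then $S_p$ is a \emph{Halphen surface of index $n$}. It has an elliptic fibration $v\colon S_p\to\PP^1$ with polar divisor $nD$. We normalize $v$, by an affine change, so that the smallest closed disc containing its finite critical values is the unit disc. The period ratio of the fibres is then a holomorphic map $\tau^*\colon\{1<|v|\le\infty\}\to\HH$; see Section~\ref{s:halphen}.

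\begin{defn}
The \emph{variation} of a Halphen surface $S_p$ is
\[
\kappa(p)=\max_{|v|\ge2}d_{\HH}\bigl(\tau^*(v),\tau^*(\infty)\bigr),
\]
where $d_\HH$ is the hyperbolic distance.
\end{defn}

The variation vanishes exactly when the fibration is isotrivial, and $\kappa\le\log3$ by the Schwarz--Pick lemma.

Now let $\nu$ be non-torsion. For each $n\ge1$ choose a point $\nu_n\in\frac1n\Lambda$ nearest to $\nu$, and put
\[
p^{(n)}=(p_1,\dots,p_8,\,p_9+\nu_n-\nu).
\]
This defines a Halphen surface whose index divides $n$.

\begin{thm}[Linearization criterion]\label{t:main}
A configuration $p$ with non-torsion $\nu$ is linearizable if and only if
\[
\sup_{n\ge1}\left(\frac{\kappa(p^{(n)})}{\|n\nu\|}\right)^{1/n}<\infty .
\]
\end{thm}

The principle that obstructions at resonant parameters cause divergence at nearby parameters is classical~\cite{Cr,Ar}. Theorem~\ref{t:main} makes it quantitative for these surfaces, and shows that there is no other cause of divergence.

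\subsection{Rigidity and explicit examples}

For $x\in\C^k$ define the \emph{exponent}
\[
\beta(x)=\limsup_{n\to\infty}\frac1n\log\frac1{\|nx\|}\in[0,\infty],
\]
so that torsion points have infinite exponent. Since $\kappa$ is bounded, $\beta(\nu)<\infty$ implies linearizability. This implication needs only \cite{CFSTZ} and Lemma~\ref{l:series} below. Our concern is the case $\beta(\nu)=\infty$, where the individual points matter.

\begin{thm}[Rigidity]\label{t:rigid}
Assume that the two points $i$ and $e^{2\pi i/3}$ have finite exponent with respect to $\Lambda$. Let $\nu$ be non-torsion with $\beta(\nu)=\infty$. If $p$ is linearizable, then $\beta(p)=\infty$. In particular:
\begin{enumerate}
\item[(a)] if one of the points $p_j$ has finite exponent, then $p$ is not linearizable;
\item[(b)] the linearizable configurations with sum $\nu$ have Hausdorff dimension zero.
\end{enumerate}
\end{thm}

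The hypothesis on $\Lambda$ holds for almost every $\tau$. By Liouville's inequality it holds for every algebraic $\tau$ outside $\Q(i)\cup\Q(e^{2\pi i/3})$. For example, take
\[
\tau=\sqrt{-2},\qquad p_k=k\sqrt2\quad(k\le8),\qquad p_9=-36\sqrt2+\sum_{j\ge1}\frac1{q_j},
\]
where $q_1=2$ and $q_{j+1}=2^{q_j^2}$. These are nine distinct points, the normal bundle is not torsion, and by (a) the cubic is not linearizable.

\subsection{Exceptional configurations}

The set in Theorem~\ref{t:rigid}(b) is never empty, and it is not explained by the presence of $(-2)$-curves.

\begin{thm}\label{t:exceptional}
For every $\tau$ and every non-torsion $\nu$, there are uncountably many linearizable configurations $p$ with sum $\nu$ such that $S_p\setminus D$ contains no compact curve.
\end{thm}

The proofs use the holomorphic Poisson structure vanishing on $D$. In Section~\ref{s:flat} the Hamiltonian flow of the logarithm of Ueda's coordinate reduces linearization to the growth of one power series. In Section~\ref{s:halphen} we estimate the periods of a Halphen pencil uniformly in the index. Section~\ref{s:criterion} contains the main step, which identifies the nearly resonant coefficients of the series with those periods, up to a controlled error. Theorems~\ref{t:rigid} and~\ref{t:exceptional} are proved in Section~\ref{s:arith}.

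\begin{rmk}
The ``if'' part of Theorem~\ref{t:main}, and hence Theorem~\ref{t:exceptional}, relies on the result of the preprint \cite{CFSTZ} stated below as Theorem~\ref{t:ueda}. The ``only if'' part and Theorem~\ref{t:rigid} do not.
\end{rmk}

\section{Flat neighbourhoods of the anticanonical curve}\label{s:flat}

\subsection{Conventions}

Let $\Omega$ be the meromorphic $2$-form on $S_p$ with a simple pole along $D$ and no zeros. We normalize it so that its leading term is $dz\wedge dw/w$, where $z$ is the coordinate of $\C/\Lambda$ and $w$ is a local equation of $D$. The triples $(S_p,D,\Omega)$ form a smooth projective family over $\C^9$. The letters $C,c$ denote positive constants which may change from line to line and never depend on $n$.

Let $H,E_1,\dots,E_9$ be the usual basis of $\operatorname{Pic}(S_p)$ and let $K$ be the canonical class. Restriction to $D$ gives the period homomorphism
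\[
\chi\colon K^\perp\to\C/\Lambda,\qquad \chi\Bigl(aH+\sum a_jE_j\Bigr)=\sum a_jp_j .
\]
A \emph{root} is a class of square $-2$ in $K^\perp$. Modulo $\Z K$ there are $240$ roots, namely $E_j-E_k$ and $\pm(H-E_j-E_k-E_l)$ with distinct indices. We use the following standard facts; see \cite{CD,Ha,Sa}.

\begin{enumerate}
\item[(F1)] A smooth rational surface with $K^2=0$ and a smooth anticanonical curve $\C/\Lambda$ is isomorphic to some $S_p$, by a map which is a translation on the curve.
\item[(F2)] The image of $H_2(S_p\setminus D,\Z)$ in $H_2(S_p,\Z)$ is $K^\perp$, and $\frac1{2\pi i}\int_\Sigma\Omega=\pm\chi([\Sigma])$ modulo $\Lambda$ for every cycle $\Sigma$ in $S_p\setminus D$.
\item[(F3)] If $\xi\in\Z^9$ and $\sum\xi_j=0$, then $(S_p,D)\cong(S_{p+\nu\xi},D)$. These are translations in the affine Weyl group of type $E_8$.
\item[(F4)] If $\nu$ has order $n$, then $|nD|$ defines a relatively minimal elliptic fibration with connected fibres, with no multiple fibre in $S_p\setminus D$.
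\end{enumerate}

\subsection{The Hamiltonian normal form}

A \emph{flat coordinate} is a system of local defining functions $w$ of $D$ whose ratios are constants of modulus one. Its monodromy is a character $\gamma\mapsto t_\gamma$ of $\Lambda$, determined by $\nu$ through an isomorphism of real Lie groups $D\cong\operatorname{Hom}(\Lambda,U(1))$. In particular
\begin{equation}\label{e:divisors}
c\|m\nu\|\le|1-t_1^m|+|1-t_\tau^m|\le C\|m\nu\| .
\end{equation}

\begin{thm}[{\cite[Theorem 1.6]{CFSTZ}}]\label{t:ueda}
A smooth elliptic curve with normal bundle of degree zero in a compact complex surface is never of Ueda type $(\gamma)$.
\end{thm}

For non-torsion $N$ all the groups $H^1(D,N^{-m})$, $m\ge1$, vanish, so $D$ has infinite Ueda type. The theorem then says that $D$ has a flat coordinate. A linearizable curve of course has one too.

Given a flat coordinate, we put $U_s=\{|w|<s\}$ and $L_s=\{|w|=s\}$ for small $s$.

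\begin{lemma}\label{l:normal}
For small $r$ there is a universal covering $\Phi\colon\C\times\{|w|<r\}\to U_r$ with $\Phi^*\Omega=dz\wedge dw/w$, whose deck transformations are
\[
\gamma\cdot(z,w)=\bigl(z+\ell_\gamma(t_\gamma w),\,t_\gamma w\bigr),\qquad
\ell_\gamma(w)=\gamma+\sum_{m\ge1}\ell_{\gamma,m}w^m .
\]
If the character $t^m$ is nontrivial, then $\ell_{\gamma,m}=c_m(1-t_\gamma^{-m})$ for a number $c_m$. If it is trivial, then $\ell_{\gamma,m}$ is additive in $\gamma$.
\end{lemma}

\begin{proof}
Define $X$ by $\iota_X\Omega=dw/w$. This vector field is holomorphic and nowhere zero near $D$, it annihilates $w$, and it equals $\partial_z$ on $D$. It is complete on $U_r$ because it preserves the proper function $|w|$.

For small $r$, a smooth retraction onto $D$ together with $w$ identifies the universal cover of $U_r$ smoothly with $\C\times\{|w|<r\}$. The level sets of $w$ in the cover are therefore connected and simply connected, so the flow of $X$ is simply transitive on each. Flowing from a holomorphic disc transverse to $D$ at $0$ gives $\Phi$.

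Deck transformations preserve $X=\partial_z$ and multiply $w$ by $t_\gamma$, so they have the stated form. The group law reads $\ell_{\gamma+\gamma'}(w)=\ell_\gamma(w)+\ell_{\gamma'}(t_\gamma^{-1}w)$. This gives additivity when $t^m$ is trivial. By symmetry it also gives $\ell_{\gamma,m}(1-t_{\gamma'}^{-m})=\ell_{\gamma',m}(1-t_\gamma^{-m})$, which proves the other assertion.
\end{proof}

The image under $\Phi$ of $\{(x\ell_\gamma(w),w):0\le x\le1,\ |w|=s\}$ is a $2$-cycle $T_\gamma\subset L_s$. It represents the tube over $\gamma\in H_1(D,\Z)$. For a continuous function $h$ on $L_s$,
\begin{equation}\label{e:tube}
\frac1{2\pi i}\int_{T_\gamma}h\,\Omega
=\mean_{|w|=s}\Bigl(\ell_\gamma(w)\int_0^1h\bigl(\Phi(x\ell_\gamma(w),w)\bigr)\,dx\Bigr).
\end{equation}

\subsection{The obstruction series}

Assume that $\nu$ is not torsion, fix a normal form, and set
\[
f(w)=\ell_\tau(w)-\tau\ell_1(w)=\sum_{m\ge1}f_mw^m .
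\]

\begin{lemma}\label{l:series}
The curve $D$ is linearizable if and only if $|f_m|\le B^m\|m\nu\|$ for some $B$ and all $m$. In that case the normal form can be chosen with $f=0$.
\end{lemma}

\begin{proof}
If $\sum c_mw^m$ converges, then $Z=z-\sum c_mw^m$ satisfies $Z\circ\gamma=Z+\gamma$. The coordinates $(Z,w)$ linearize $D$ and give a normal form with $f=0$.

Conversely, a linearization provides a holomorphic retraction onto $D$. It lifts to a function $Z$ with $Z\circ\gamma=Z+\gamma$ and $Z(z,0)=z$. The function $\partial_zZ-1$ descends to a neighbourhood of $D$ and vanishes on $D$. It is zero, since otherwise its first Taylor coefficient along $D$ would be a nonzero section of some $N^{-m}$. Thus $z-Z$ is a convergent series in $w$, and its coefficients are the $c_m$.

It remains to compare $c_m$ with $f_m=c_m\delta_m$, where
\[
\delta_m=(1-t_\tau^{-m})-\tau(1-t_1^{-m}).
\]
We have $|\delta_m|\le C\|m\nu\|$. If $\|m\nu\|$ is smaller than a suitable constant, then $|\delta_m|\ge c\|m\nu\|$, because the two brackets are purely imaginary to first order and $\tau$ is not real. For the other $m$, the numbers $c_m$ grow at most exponentially, by \eqref{e:divisors} and the convergence of $\ell_1,\ell_\tau$.
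\end{proof}

\section{Periods of Halphen pencils}\label{s:halphen}

In this section $S'=S_{p'}$ is a Halphen surface of index $n$, with $2$-form $\Omega'$ and character $t'$. We put $\Lambda'=\ker t'$, a sublattice of index $n$. All constants depend only on $\tau$.

\subsection{The period functions}

The branches of $v^{-1/n}$ form a flat coordinate. In the resulting normal form put
\[
\varpi_\gamma(v)=\gamma+\sum_{k\ge1}\ell_{\gamma,kn}\,v^{-k},
\]
which is additive in $\gamma$. For $\gamma\in\Lambda'$, Lemma~\ref{l:normal} gives $\ell_\gamma=\varpi_\gamma$. These are the periods, on the fibre $F_v$, of the $1$-form $\alpha_v$ defined by
\[
\Omega'=-\tfrac1n\,\alpha_v\wedge dv/v .
\]

In particular the monodromy on $H_1(F_v,\Z)$ about $v=\infty$ is trivial. The Euler number of $S'$ is $12$, and every non-multiple singular fibre has nontrivial monodromy \cite[Ch.~V]{BHPV}. Hence there are at least two finite critical values, and $v$ can be normalized as in the introduction. We do so from now on.

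Since $n\Lambda\subset\Lambda'$, every $\varpi_\gamma$ extends holomorphically to $\{1<|v|\le\infty\}$. The function $\tau(v)=\varpi_\tau/\varpi_1$ takes values in $\HH$, and $\tau(\infty)=\tau$. Choose a reduced basis $\gamma_1,\gamma_2$ of $\Lambda'$ and take $\tau^*=\varpi_{\gamma_2}/\varpi_{\gamma_1}$. As $\Lambda'$ has covolume $n\im\tau$,
\begin{equation}\label{e:reduced}
c\le|\gamma_1|\le Cn,\qquad \tfrac{\sqrt3}2\le\im\tau^*(\infty)\le Cn .
\end{equation}
The functions $\tau^*(v)$ and $\tau(v)$ differ by a fixed isometry of $\HH$. Since $\kappa\le\log 3$, it follows that
\begin{equation}\label{e:kappa}
c\,\kappa(p')\le\max_{|v|\ge2}|\tau(v)-\tau|\le C\kappa(p').
\end{equation}

Let $T$ be any cycle homologous in $\{1<|v|<\infty\}$ to the tube over $\gamma$. Let $h$ be holomorphic on a round annulus in $\{|v|>1\}$, centred at $0$, which contains $v(T)$ and the circle $|v|=R$. Then
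\begin{equation}\label{e:halphen-tube}
\frac1{2\pi i}\int_Th(v)\,\Omega'=\mean_{|v|=R}\bigl(h\,\varpi_\gamma\bigr).
\end{equation}
For $h=v^k$, $k\in\Z$, this follows from \eqref{e:tube} and Stokes' theorem. The general case follows by Laurent expansion.

\subsection{Estimates uniform in the index}

\begin{lemma}\label{l:uniform}
There is a constant $C_1\ge2$ with the following properties.
\begin{enumerate}
\item[(a)] $|\varpi_1(v)-1|\le\frac12$ for $|v|\ge C_1n$.
\item[(b)] For $R\ge C_1n$,
\[
\int_{\{|v|<R\}}\Omega'\wedge\overline{\Omega'}\ \ge\ \frac cn\log\frac R{C_1n}.
\]
\item[(c)] If $\tau(v)=\tau+\sum_{k\ge1}\tau_kv^{-k}$, then $\kappa(p')\le C\max_{1\le k\le12}|\tau_k|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Omega'$ has no zeros, so $\alpha_v/v$ generates the relative dualizing sheaf over $\C$. By Kodaira's theory \cite[Ch.~V]{BHPV}, the invariants $g_2,g_3,\Delta$ of $(F_v,\alpha_v/v)$ are entire functions of $v$, and $\Delta$ vanishes exactly at the critical values. The period lattice of $\alpha_v$ tends to $\Lambda'$ at infinity. Therefore $g_2,g_3$ are polynomials of degrees at most $4,6$, and
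\begin{equation}\label{e:disc}
\varpi_{\gamma_1}(v)^{-12}\Delta(\tau^*(v))=\gamma_1^{-12}\Delta(\tau^*(\infty))\prod_{j=1}^{12}\Bigl(1-\frac{v_j}v\Bigr),\qquad|v_j|\le1 .
\end{equation}
In \eqref{e:disc}, $\Delta$ denotes the modular discriminant on $\HH$.

For $|v|\ge2$ the Schwarz--Pick lemma gives $d_\HH(\tau^*(v),\tau^*(\infty))\le C/|v|$ and $\im\tau^*(v)\ge\frac14$. By \eqref{e:reduced}, $|\tau^*(v)-\tau^*(\infty)|\le Cn/|v|$. The derivative of $\log\Delta$ is bounded on $\{\im\ge\frac14\}$, so \eqref{e:disc} gives
\[
\bigl|\log(\varpi_{\gamma_1}(v)/\gamma_1)\bigr|\le Cn/|v| .
\]
Now $\varpi_1=\varpi_{\gamma_1}(a+b\tau^*)$ with $a,b$ real, and $\log(a+b\tau^*)$ is $1$-Lipschitz in $\tau^*$ for $d_\HH$. This proves (a).

For $|v|\ge C_1n$ the flat area of $(F_v,\alpha_v)$ is $n|\varpi_1|^2\im\tau(v)\ge cn$. Integrating against $n^{-2}|dv/v|^2$ gives (b).

The $j$-invariant of $F_v$ is a rational function of degree at most $12$. Hence $\tau(v)$ is constant or takes each value at most $12$ times. Cartwright's theorem \cite[Ch.~2]{Hay} states that a holomorphic function $\sum a_k\zeta^k$ on the unit disc which takes each value at most $q$ times is bounded by $A(q)\max_{k\le q}|a_k|\,(1-|\zeta|)^{-2q}$. Applying it to $\tau(1/\zeta)-\tau$ and using \eqref{e:kappa} proves (c).
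\end{proof}

\subsection{Removing the multiple fibre}

The next lemma undoes Kodaira's logarithmic transformation. It is used only for Theorem~\ref{t:rigid}.

\begin{lemma}\label{l:jacobian}
There is a Halphen surface $Y$ of index one, with anticanonical curve $D'=\C/\Lambda'$, such that $Y\setminus D'\cong S'\setminus D$ over the $v$-line. For $j\ne k$, the point $n(p'_j-p'_k)\in D'$ is the period of a root of $Y$.
\end{lemma}

\begin{proof}
Since $t'$ has finite order, $\sum_{n\nmid m}c_mw^m$ converges. After subtracting it from $z$ we have $\ell_\gamma=\varpi_\gamma$ for all $\gamma$. Choose $\gamma_0$ with $t'_{\gamma_0}=e^{2\pi i/n}$ and put
\[
\tilde z=z-\frac n{2\pi i}\,\varpi_{\gamma_0}\log w,\qquad u=w^n .
\]
This identifies a punctured neighbourhood of $D$ with the family of tori $\C/\{\varpi_\gamma:\gamma\in\Lambda'\}$ over a punctured $u$-disc. Filling in $D'$ over $u=0$ gives $Y$.

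The form $n\Omega'=d\tilde z\wedge du/u$ shows that $D'$ is anticanonical. Thus $K_Y^2=0$ and all plurigenera vanish. The Euler number is $12$, so $\chi(\mathcal O_Y)=1$ and $b_1(Y)=0$. Hence $Y$ is projective, and it is rational by Castelnuovo's criterion. Now (F1) applies.

Represent $E_j-E_k$ by a cycle in $S'\setminus D$. It has square $-2$ in $Y$ as well, so it is a root there. Its period is $\pm n(p'_j-p'_k)$ modulo $\Lambda'$, by (F2) applied to both surfaces.
\end{proof}

\section{The linearization criterion}\label{s:criterion}

We now compare a surface with non-torsion normal bundle to a nearby Halphen surface. The point is that the function $v$ on the latter is forced to resemble $w^{-n}$ on the former.

\subsection{Comparison of periods}

\begin{prop}\label{p:compare}
Let $p$ have non-torsion $\nu$, and fix a normal form with obstruction series $f$. There is a constant $B$ such that for every Halphen configuration $p'$, of index $n$ and at distance $\eps=|p-p'|$:
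\begin{enumerate}
\item[(a)] $|f_{kn}|\le B^{kn}\bigl(\kappa(p')+\eps\bigr)$ for all $k\ge1$;
\item[(b)] if $f=0$, then $\kappa(p')\le B^n\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants may now depend on $p$ and on the normal form, but not on $p'$. The series $f$ converges and $\kappa$ is bounded, so both claims are trivial when $\eps\ge B_0^{-n}$ for a fixed $B_0$. We therefore assume $\eps<B_0^{-n}$, with $B_0$ as large as needed. Since $0<\|n\nu\|\le Cn\eps$, this also makes $n$ as large as needed.

Rescale $w$ so that the normal form holds on $U_8$, and write $S=S_p$ and $K_s=S\setminus U_s$. A smooth trivialization of the family near $p$ identifies $S_{p'}$ with $S$, by a diffeomorphism equal to the identity on $D$. The two complex structures then satisfy $J'-J=O(\eps)$ in every $C^l$ norm. Also $\Omega'-\Omega=O(\eps)$ on compact subsets of $S\setminus D$.

Let $v$ be the normalized Halphen function, which is $J'$-holomorphic on $S\setminus D$, and put $M=\max_{K_2}|v|$.

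\smallskip
\emph{Step 1: bounds for $v$.}
Every singular fibre over $\C$ contains a rational curve. Such a curve has nonzero homology class, so it cannot lie in the aspherical set $U_2$. Hence $v(K_2)$ contains all finite critical values. The origin lies in their convex hull, being the centre of the smallest disc containing them. Consequently
\begin{equation}\label{e:osc}
1\le M\le2\max_{K_2}|v-a|\qquad\text{for every }a\in\C .
\end{equation}

Let $\sigma=1/\Omega'$, a section of the anticanonical bundle. We measure it with a Hermitian metric which is smooth on the whole family, and fix a smooth family $\omega'$ of K\"ahler forms. The function $\psi=\frac1n\log|v|+\log|\sigma|$ satisfies $dd^c\psi\ge-C\omega'$ on $S_{p'}$, because $v\sigma^n$ is a holomorphic section. Green's formula gives $\int(\sup\psi-\psi)\,\omega'^2\le C$, and hence $\sup\psi\le\sup_{K_2}\psi+C$. Thus, for some $C_0\ge1$,
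\begin{equation}\label{e:growth}
|v|\le C_0^n\,|w|^{-n}M\qquad\text{on }U_6\setminus D .
\end{equation}
Fix $s_0=1/(4C_0)$. In Steps 2 and 3, ``$O(\eta)$'' means ``bounded by $C^n\eps M$''. By the choice of $B_0$, each such error is at most $2^{-n}M$.

\smallskip
\emph{Step 2: $v$ is almost a holomorphic function of $w^n$.}
By \eqref{e:growth} and Cauchy's estimates, the derivatives of $v$ of any fixed order are bounded by $C^nM$ on $A=\{s_0/2\le|w|\le5\}$. With respect to $J$ we therefore have
\[
\dbar v=\tfrac i2\,dv\circ(J-J')=O(\eta)\qquad\text{in }C^3(A).
\]
The fields $X=\partial_z$ and $\bar X$ commute, are tangent to each compact hypersurface $L_s$, and preserve the measure $|dz|^2\,d\arg w$ on it. Integration by parts gives
\[
\int_{L_s}|Xv|^2=\int_{L_s}|\bar Xv|^2 .
\]
So $Xv=O(\eta)$ in $L^2(A)$. As $X$ is holomorphic, $\dbar(Xv)=O(\eta)$ in $C^2(A)$. Interior elliptic estimates now give $|Xv|+|\bar Xv|=O(\eta)$ pointwise on $\{s_0\le|w|\le4\}$.

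Put $g(w)=v(\Phi(0,w))$ on this annulus. For $z$ in any fixed bounded set, $v(\Phi(z,w))=g(w)+O(\eta)$. Since $\Phi(0,w)=\Phi(\ell_\gamma(t_\gamma w),t_\gamma w)$, we get
\[
g(t_\gamma w)=g(w)+O(\eta),\qquad\gamma=1,\tau .
\]
The same holds with $t'_\gamma$ in place of $t_\gamma$, because $|t'_\gamma-t_\gamma|\le C\eps$. Every $n$-th root of unity is a product of at most $n$ factors $t'_1,t'_\tau$. Hence $g$ is invariant under all $n$-th roots of unity up to $O(\eta)$.

Subtract from $g$ the Cauchy transform of $\partial_{\bar w}g$, which is $O(\eta)$, and average over the $n$-th roots of unity. We obtain a function $G(u)=\sum G_ku^k$, continuous on $s_0^n\le|u|\le4^n$ and holomorphic inside, such that
\begin{equation}\label{e:approx}
v(\Phi(z,w))=G(w^n)+O(\eta)\qquad(|z|\le C,\ s_0\le|w|\le4).
\end{equation}
We take the bound on $|z|$ large enough for these points to cover every $L_s$ in this range, and to include the parametrizations of $T_1$ and $T_\tau$.

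\smallskip
\emph{Step 3: the term $G_{-1}u^{-1}$ dominates.}
Apply Cauchy's inequalities on the two boundary circles, using $|v|\le M$ on $L_4$ and \eqref{e:growth} on $L_{s_0}$. They give
\[
|G_k|\le2M\,4^{-nk}\quad(k\ge0),\qquad|G_{-k}|\le2M\,4^{-n(k-1)}\quad(k\ge2).
\]
Write $\lambda=G_{-1}$. By \eqref{e:approx},
\[
|v-G_0|\le2^{-n}|\lambda|+C2^{-n}M
\]
on $L_2$, and hence on $K_2$ by the maximum principle. For large $n$, \eqref{e:osc} yields $|\lambda|\ge2^nM/3$. In particular $|\lambda|\ge2C_1n$, and
\begin{equation}\label{e:leading}
G(u)/\lambda=1/u+O(2^{-n})\qquad(\tfrac14\le|u|\le4).
\end{equation}

\smallskip
\emph{Step 4: $\lambda$ is at most exponentially large.}
By \eqref{e:approx} and \eqref{e:leading}, $|v|=(1+O(2^{-n}))|\lambda|$ on $L_1$. The set $\{|v|<|\lambda|/2\}$ is connected, because the fibres are. It meets $K_2$ and misses $L_1$, so it lies in $K_1$. Its volume for $\Omega'\wedge\overline{\Omega'}$ is therefore bounded independently of $p'$. Lemma~\ref{l:uniform}(b) gives
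\begin{equation}\label{e:lambda}
M\le|\lambda|\le C^n .
\end{equation}
We have also shown that $|v|>1$ on $\overline{U_1}\setminus D$. So \eqref{e:halphen-tube} applies to the cycles $T_1,T_\tau\subset L_1$.

\smallskip
\emph{Step 5: conclusion.}
Let $h$ be bounded and holomorphic on $\mathcal A=\{|\lambda|/2<|v|<2|\lambda|\}$. We compute the integral of $h(v)\Omega'$ over $T_\tau-\tau T_1$ in two ways. One is \eqref{e:halphen-tube}. In the other we replace $\Omega'$ by $\Omega$, and use \eqref{e:tube}, \eqref{e:approx} and Cauchy's estimate for $h'$. The result is
\begin{equation}\label{e:key}
\Bigl|\mean_{|w|=1}\bigl(h(G(w^n))f(w)\bigr)-\mean_{|v|=|\lambda|}\bigl(h\,\varpi\bigr)\Bigr|\le C^n\eps\,\sup_{\mathcal A}|h|,
\end{equation}
where
\[
\varpi=\varpi_\tau-\tau\varpi_1=\varpi_1\cdot(\tau(v)-\tau).
\]

By \eqref{e:leading} and Rouch\'e's theorem, for $v\in\mathcal A$ the equation $G(u)=v$ has exactly one solution $u(v)$ with $\frac13<|u|<3$. It depends holomorphically on $v$. For $h=u(v)^{-k}$ the first mean in \eqref{e:key} is $f_{kn}$. Moreover $|\varpi|\le C\kappa(p')$ on $|v|=|\lambda|$, by Lemma~\ref{l:uniform}(a) and \eqref{e:kappa}. Hence
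\[
|f_{kn}|\le3^k\bigl(C\kappa(p')+C^n\eps\bigr),
\]
which proves (a).

If $f=0$, take $h=v^k$ for $1\le k\le12$. By \eqref{e:key} and \eqref{e:lambda}, the coefficients of $v^{-1},\dots,v^{-12}$ in $\varpi$ are at most $C^n\eps$. Its constant term is zero. By Lemma~\ref{l:uniform}(a), the coefficient of $v^{-k}$ in $1/\varpi_1$ is at most $2(C_1n)^k$. Thus $|\tau_k|\le C^n\eps$ for $k\le12$, and (b) follows from Lemma~\ref{l:uniform}(c).
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

The index of $p^{(m)}$ divides $m$, and $|p-p^{(m)}|=\|m\nu\|/m$. We may assume $B\ge1$ in Proposition~\ref{p:compare}.

If $p$ is linearizable, choose a normal form with $f=0$. Part (b) gives $\kappa(p^{(m)})\le B^m\|m\nu\|$ for all $m$.

Conversely, suppose that $\kappa(p^{(m)})\le A^m\|m\nu\|$ for all $m$. A normal form exists by Theorem~\ref{t:ueda} and Lemma~\ref{l:normal}. Part (a), with $p'=p^{(m)}$ and $kn=m$, gives
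\[
|f_m|\le B^m(A^m+1)\|m\nu\| .
\]
By Lemma~\ref{l:series}, $p$ is linearizable. \qed

\section{Super-exponentially small divisors}\label{s:arith}

By the criterion, a linearizable surface with $\beta(\nu)=\infty$ is approximated by Halphen pencils which are very nearly isotrivial. We first show how restrictive this is, and then construct examples.

\subsection{Nearly isotrivial fibrations}

Let $\mathcal M$ be the set of $(a,b,P_1,\dots,P_9)$ such that $a^3-27b^2=1$ and the $P_j$ are points with sum zero on the projective cubic $y^2=4x^3-ax-b$. Embedding $\PP^2$ as a compact real algebraic set makes $\mathcal M$ a closed semialgebraic subset of a Euclidean space. Each point of $\mathcal M$ defines a Halphen surface of index one, with normalized function $v$, functional invariant $j(v)$ and period homomorphism $\chi$. Set
\[
\phi=\max_{|v|\ge2}|j(v)-j(\infty)|,\qquad
\theta=\max_{\alpha\text{ a root}}\ \frac1{1+|y(2\chi(\alpha))|},
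\]
where $y=\infty$ at the origin of the cubic.

\begin{lemma}\label{l:loj}
There are constants $C,q,q'$ such that $(|ab|\,\theta)^q\le C(1+|a|+|b|)^{q'}\phi$ on $\mathcal M$.
\end{lemma}

\begin{proof}
The fibrations form an algebraic family. The smallest disc containing the twelve roots of the discriminant has positive radius, and it depends continuously and semialgebraically on those roots. Hence $\phi$ is continuous and semialgebraic. So is $\theta$, which is a maximum of $240$ such functions because $\chi(K)=0$.

Suppose that $\phi=0$ and $ab\ne0$. Then $j$ is constant and different from $0$ and $1728$. By Kodaira's classification the singular fibres are two fibres of type $I_0^*$. Their components span a sublattice $D_4\oplus D_4$ of $K^\perp/\Z K\cong E_8$, on which $\chi$ vanishes. The discriminant group of $D_4\oplus D_4$ is killed by $2$, so $2\chi=0$ and $\theta=0$.

Thus $|ab|\theta$ vanishes wherever $\phi$ does. By the semialgebraic \L ojasiewicz theorem, a power of $|ab|\theta$ is the product of $\phi$ and a continuous semialgebraic function. On a closed set such a function grows at most polynomially \cite[Theorem 2.6.6 and Proposition 2.6.2]{BCR}.
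\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Call a sequence of numbers \emph{negligible} if the $n$-th roots of their absolute values tend to zero. Since $\beta(\nu)=\infty$, there are Halphen configurations $p'$, with indices $n\to\infty$, for which $|p-p'|$ is negligible. By Proposition~\ref{p:compare}(b), $\kappa(p')$ is negligible.

Let $Y$ be given by Lemma~\ref{l:jacobian}. Choose $\mu$ with $\mu^{12}=\Delta(\Lambda')$, so that $\mu\Lambda'$ has discriminant one. Then $Y$ defines a point of $\mathcal M$. By \eqref{e:reduced} and the $q$-expansions of $\Delta$ and $j$,
\[
|\mu|^{-1}\le C^n,\qquad|a|+|b|\le C^n,\qquad\phi\le C^n\kappa(p').
\]
Lemma~\ref{l:loj} shows that $|ab|\theta$ is negligible. After passing to a subsequence, either $ab$ or $\theta$ is negligible.

Suppose that $ab$ is negligible. Then so is $j(\infty)(j(\infty)-1728)$. Along a subsequence, the reduced modulus $\tau^*(\infty)$ is at negligible distance from one of $i$, $e^{2\pi i/3}$, $e^{2\pi i/3}+1$. Put $\zeta=i$ in the first case and $\zeta=e^{2\pi i/3}$ in the other two. Then $\zeta\gamma_1$ and $\zeta\gamma_2$ are at negligible distance from $\Lambda'$. The element $n\in\Lambda'$ has coordinates $O(n)$ in the reduced basis, so $\|n\zeta\|$ is negligible. This contradicts $\beta(\zeta)<\infty$.

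Hence $\theta$ is negligible. The point $z\in\C/\Lambda'$ has coordinate $y=\mu^{-3}\wp'_{\Lambda'}(z)$, and
\[
|\wp'_{\Lambda'}(z)|\le2\sum_{\gamma\in\Lambda}|z-\gamma|^{-3}\le C\|z\|^{-3}.
\]
Together with Lemma~\ref{l:jacobian}, this shows that $\|2n(p'_j-p'_k)\|$ is negligible for all $j,k$. Now
\[
9p'_j=\sum_kp'_k+\sum_k(p'_j-p'_k),\qquad n\sum_kp'_k\in\Lambda .
\]
So $\|18np'\|$ is negligible, and therefore so is $\|18np\|$. Thus $\beta(p)=\infty$.

Assertion (a) follows because $\beta(p_j)\ge\beta(p)$. For (b), note that a bounded part of $\{\beta=\infty\}\subset\C^9$ lies in the upper limit, as $n\to\infty$, of unions of $O(n^{18})$ balls of radius $e^{-n}$. Such a set has Hausdorff dimension zero.
\end{proof}

\subsection{Construction of the exceptional configurations}

\begin{proof}[Proof of Theorem~\ref{t:exceptional}]
We start from a surface of Kummer type. Let $t$ be the character attached to $\nu$, and let $\Lambda$ act on $\C\times\PP^1$ by $(z,w)\mapsto(z+\gamma,t_\gamma w)$. On the resulting ruled surface, the involution $(z,w)\mapsto(-z,1/w)$ has isolated fixed points, preserves $dz\wedge dw/w$, and exchanges its two polar curves.

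The minimal resolution of the quotient therefore has a linearizable anticanonical curve $D$ with monodromy $t$. It has no holomorphic $1$-form, since $dz$ is anti-invariant, so it is rational. By (F1) it is $S_{p^0}$ for a configuration $p^0$ with sum $\nu$.

Next choose integers $m_1<m_2<\cdots$ such that
\[
\|m_j\nu\|\le\|n\nu\|\quad(1\le n\le m_j),\qquad\|m_{j+1}\nu\|\le\tfrac14\|m_j\nu\| .
\]
This is possible because $\nu$ is not torsion and $\liminf\|n\nu\|=0$. Let $d_j\in\C$ be a shortest representative of $m_j\nu$ modulo $\Lambda$. The sums
\[
s=\sum_jb_jd_j,\qquad b_j\in\{0,1\},
\]
are pairwise distinct, so there are uncountably many of them. Put
\[
\xi=(1,2,\dots,8,-36),\qquad p=p^0+s\xi .
\]
This configuration has sum $\nu$.

Given $n$, let $m=\sum_{m_j\le n}b_jm_j$. Then $0\le m\le n^2$ and $\|s-m\nu\|\le2\|n\nu\|$. It follows that
\[
\|s-m\nu_n\|\le(n+2)\|n\nu\| .
\]
By (F3), the configurations $p^{(n)}$ and $p^{(n)}-m\nu_n\xi$ define isomorphic Halphen surfaces. Modulo $\Lambda^9$, the second lies within $Cn\|n\nu\|$ of $p^0$. Proposition~\ref{p:compare}(b), applied at $p^0$, gives
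\[
\kappa(p^{(n)})\le CnB^n\|n\nu\| .
\]
By Theorem~\ref{t:main}, $p$ is linearizable.

Finally, let $\Gamma$ be an irreducible compact curve in $S_p\setminus D$. Its class lies in $K^\perp$ and has period zero. It is not a multiple of $K$, because $\nu$ is not torsion. By the Hodge index theorem and adjunction, it is a root. The entries of $\xi$ are distinct and no three of them have sum zero, so the period of each root is a nonconstant affine function of $s$. Only countably many $s$ make one of these periods vanish modulo $\Lambda$. Discarding them completes the proof.
\end{proof}

\end{document}
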